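\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\Tors}{{\rm Tors}}
\newcommand{\pf}{\noindent\underline{Proof:} }
\newcommand{\pfof}[1]{\noindent\underline{Proof of #1:} }
\newcommand{\QED}{\par\noindent QED\medskip}

\title{Monopoles with two spinors and the $11/8$-conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\em Je est un autre.}

(Rimbaud)

\begin{abstract}
\noindent Up to orientation, the intersection form of a closed smooth spin four-manifold is $2k(-E_8)\oplus bH$. The $11/8$-conjecture predicts that $b\geq 3k$. This was known for $k\leq 3$, and Hopkins, Lin, Shi and Xu showed that the existence of Furuta's equivariant map cannot decide the case $k=4$. We prove that $b\geq 2k+4$ whenever $k$ is a positive multiple of four. In particular the $11/8$-conjecture holds when the signature is at most $64$ in absolute value, and when the second Betti number is less than $104$. A counterexample to our inequality would have a non-zero Seiberg-Witten invariant coming from a moduli space of positive dimension. We exclude this by localization in an $SU(2)\times U(1)$ gauge theory with two spinors.
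\end{abstract}

\tableofcontents

\section{Introduction}

The Casson-like invariant that Marcolli \cite{Ma} extracts from Seiberg-Witten Floer homology is a signed count of isolated monopoles. It was asked from the start what can be learned from the moduli spaces of positive dimension (\cite{W}, \cite[\S 9]{Ma2}). Their most striking use has been in the problem of deciding which quadratic forms belong to smooth four-manifolds. This problem has also guided the later development of the Floer theory \cite{Man}, \cite{Lin}.

In the simply connected case only the even forms remain undecided. Let $X$ be a closed smooth spin four-manifold, oriented so that its signature is $\sigma=-16k\leq 0$. Its intersection form is $2k(-E_8)\oplus bH$, where $H$ is the hyperbolic plane and $b=b^+(X)$. Matsumoto's $11/8$-conjecture \cite{Mat} asserts that $b\geq 3k$, that is, $b_2\geq\frac{11}{8}|\sigma|$.

Furuta \cite{Fu} obtained from the monopole equations a $Pin(2)$-equivariant map of spheres, and deduced that $b\geq 2k+1$ for $k>0$. After several refinements, among them \cite{FKM}, \cite{Sch}, \cite{FK}, the possibilities were determined by Hopkins, Lin, Shi and Xu \cite{HLSX}. For $k\geq 2$, a stable map of Furuta's kind exists if and only if
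\begin{equation}
b\geq\left\{\begin{array}{ll}
2k+2, & k\equiv 1,2,5,6 \pmod 8,\\
2k+3, & k\equiv 3,4,7 \pmod 8,\\
2k+4, & k\equiv 0\pmod 8.
\end{array}\right.
\label{hlsx}
\end{equation}
Jones had conjectured the bound $2k+4$ for all positive multiples $k$ of four, and (\ref{hlsx}) shows that this is false for maps of spheres. We prove that it is true for manifolds.

\begin{thm}
\label{main}
If a closed smooth spin four-manifold has intersection form $2k(-E_8)\oplus bH$, where $k$ is a positive multiple of four, then $b\geq 2k+4$.
\end{thm}

This is new for every $k\equiv 4\pmod 8$. For $k=4$ it is sharp, by the connected sum of four $K3$ surfaces. It excludes the form $8(-E_8)\oplus 11H$ of rank $86$, which was the first open case of the $11/8$-conjecture.

\begin{corol}
\label{cor}
The $11/8$-conjecture holds for closed smooth spin four-manifolds with $|\sigma|\leq 64$, and for those with $b_2<104$. Every closed simply connected smooth four-manifold with $b_2<104$ is homeomorphic to a (possibly empty) connected sum of copies of $\pm\CC P^2$, $S^2\times S^2$ and $\pm K3$.
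\end{corol}

We do not improve the slope $10/8$, and the conjecture remains open for $k\geq 5$.

The proof has two parts. In section \ref{spin} we show that, when $4\mid k$ and $b=2k+3$, the spin structure has a non-zero Seiberg-Witten invariant, although its moduli space has dimension $2k-4$. Sections \ref{two} and \ref{loc} supply a vanishing theorem that forbids this. Its statement is the case $b_1=0$ of the simple type conjecture \cite[Conjecture 1.6.2]{KM}. The results in the literature concern special classes such as symplectic manifolds \cite{T}, or give divisibility properties and dimension bounds \cite{BF}, \cite{KNY}, \cite{KKNY}. They do not cover the case needed here, so we include a complete proof.

Several ideas are borrowed. Circle actions on spaces of non-abelian monopoles were introduced by Pidstrigach and Tyurin \cite{PT} and Okonek and Teleman \cite{OT}, and developed by Feehan and Leness \cite{FL}. That non-abelian theories impose sum rules on the abelian invariants is the principle of Mari\~no, Moore and Peradze \cite{MMP}. With our choice of gauge group and spinors, the fixed loci are products of two abelian moduli spaces, as happens for Quot schemes \cite{OP}. Our perturbations do not see the positions of bubbles, like those of Kronheimer \cite{Kr}. This allows us to forget these positions, and no gluing theorem is needed. The interplay between the equivariant degree and the Seiberg-Witten invariant goes back to \cite{FKM}, and the $KO$-theory that we use is that of \cite{Sch}, \cite{FK}, \cite{Lin}.

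\vspace{.3cm}

\noindent 2020 Mathematics Subject Classification: 57K41, 57K40, 19L47.

\section{Preliminary definitions and notation}

Until section \ref{spin}, $X$ is a closed connected oriented Riemannian four-manifold with $b_1=0$ and $b^+\geq 2$. We fix an orientation of the space $H^+$ of self-dual harmonic forms. The torsion subgroup of $H^2(X,\ZZ)$ is denoted by $\Tors$. Other homology and cohomology groups have rational coefficients. Connections and spinors are of class $L^6_1$, gauge transformations are of class $L^6_2$, and equations take values in $L^6$. The embedding $L^6_1\subset C^0$ is compact.

Let $s$ be a $Spin_c$ structure with spinor bundles $S^\pm$. We write $s+e$ for its twist by $e\in H^2(X,\ZZ)$. For a $Spin_c$ connection ${\bf B}$, let $F_{\bf B}$ be half the curvature of the determinant line. The Seiberg-Witten equations are
\[ D_{\bf B}\psi=0,\qquad F^+_{\bf B}=q(\psi)+\eta, \]
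where $\langle q(\psi),\omega\rangle=\langle\omega\cdot\psi,\psi\rangle$ for $\omega\in i\Lambda^+$, and $\eta$ is a perturbation.

We recall the standard facts \cite{Mo}. The space $\hat{\cal B}(s)$ of gauge classes of pairs with $\psi\not\equiv 0$ has cohomology $\QQ[U]$. Here $U$ is the Chern class of the line bundle defined by evaluating gauge transformations at a base point $y_0\in X$. For generic $\eta$ the moduli space $M(s)\subset\hat{\cal B}(s)$ is a closed oriented manifold of dimension
\[ d(s)=\frac{c_1(s)^2-\sigma}{4}-(1+b^+). \]
One sets $SW(s)=\langle U^{d(s)/2},[M(s)]\rangle$, and $SW(s)=0$ if $d(s)$ is odd or negative. Thus $SW(s)=0$ if and only if $[M(s)]=0$. The structure $s$ is {\em basic} if $SW(s)\neq 0$. There are finitely many basic structures.

We also use the Euler class of a Fredholm section \cite{Br}. Let $\Phi$ be a Fredholm section of a Banach bundle over a Banach manifold ${\cal F}$, with compact zero set and oriented determinant line. Let $P_w$ be a family of sections with compact derivative, depending linearly on $w$ in a finite dimensional oriented space $W^0$. Suppose that $\Phi(x)+P_w(x)$ is transverse to zero at all its zeros of the form $(x,0)$. Its transverse zeros form an oriented manifold. On any open subset $F$ of this manifold that contains the zeros with $w=0$, the Thom class of $W^0$ pulls back under $w$ to a compactly supported class
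\begin{equation}
\tau^0\in H^*_c(F).
\label{tau}
\end{equation}
The {\em Euler class} of $\Phi$ is the image in $H_*({\cal F})$ of the Poincar\'e dual of $\tau^0$. It is independent of the choices, and invariant under homotopies with compact total zero set. If $\Phi$ is transverse, it is the class of the zero set. Adding a complex bundle of rank $r$, with the zero section, caps it with $c_r$ of that bundle.

The next two sections prove the following vanishing theorem.

\begin{thm}
\label{vanish}
If $b_1(X)=0$, $b^+(X)\geq 2$ and $d(s)>0$, then $SW(s)=0$.
\end{thm}

\section{Monopoles with Two Spinors}
\label{two}

Suppose that theorem \ref{vanish} fails, and let $d\geq 2$ be the largest dimension of a basic structure. Consider the real Chern classes of the basic structures of dimension $d$. Choose such a structure $s$ whose class is a vertex of their convex hull. Fix any $s'\in s+\Tors$. We shall prove that
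\begin{equation}
\sum_{e\in\Tors}SW(s+e)\,SW(s'-e)=0.
\label{relation}
\end{equation}

\subsection{The Equations}

Let $S^\pm$ and $S'^\pm$ be the spinor bundles of $s$ and $s'$, with fixed smooth connections. Let $L$ be a Hermitian line bundle with a fixed smooth connection. We also write $L$ for its Chern class. Since $b^+>0$, we may take $L^2$ positive and as large as we please. We require in particular that $s-s'-2L$ is not a difference of two basic structures. Let $N=L^{-1}$, regarded as a bundle without a preferred connection.

For each {\em level} $\ell\geq 0$, let $V=V_\ell$ be an $SU(2)$-bundle with
\[ c_2(V_\ell)=-L^2-\ell. \]
The space ${\cal A}_\ell$ consists of the configurations $x=(A,B,\Psi_1,\Psi_2)$, where $A$ is an $SU(2)$-connection on $V$, $B$ is a unitary connection on $N$, and
\[ \Psi_1\in\Gamma(S^+\otimes N\otimes V),\qquad \Psi_2\in\Gamma(S'^+\otimes L\otimes V). \]
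A gauge transformation is a pair $(g,u)$, with $g$ an automorphism of $V$ and $u:X\to S^1$ an automorphism of $N$. It sends $\Psi=(\Psi_1,\Psi_2)$ to $(ug\Psi_1,g\Psi_2)$.

A form $\omega\in\Lambda^+\otimes({\mathfrak{su}}(V)\oplus i\RR)$ acts on $\Psi$ by Clifford multiplication and the infinitesimal gauge action. Define the quadratic map $\mu$ by $\langle\mu(\Psi),\omega\rangle=\langle\omega\cdot\Psi,\Psi\rangle$, using the metric on ${\mathfrak{su}}(2)$ for which ${\rm diag}(i,-i)$ has length one. The equations are
\begin{equation}
(F_A^+,F_B^+)=\mu(\Psi),\qquad D_{A,B}\Psi_1=0,\qquad D_A\Psi_2=0.
\label{eqs}
\end{equation}
We enlarge their target by $d$ copies of the fibre $N_{y_0}$, setting
\begin{align*}
{\cal E}={}&L^6(\Lambda^+\otimes({\mathfrak{su}}(V)\oplus i\RR))\oplus L^6(S^-\otimes N\otimes V)\\
&\oplus L^6(S'^-\otimes L\otimes V)\oplus N_{y_0}^{\oplus d}.
\end{align*}
Then (\ref{eqs}) reads $\Phi(x)=0$, where
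\[ \Phi(x)=\big((F_A^+,F_B^+)-\mu(\Psi),\ D_{A,B}\Psi_1,\ D_A\Psi_2,\ 0\big)\in{\cal E}. \]

\begin{lem}
\label{proper}
There is a constant $c>0$ such that $|\mu(\Psi)|^2\geq c|\Psi|^4$ pointwise.
\end{lem}

\pf By homogeneity it suffices to show that $\mu(\Psi)=0$ implies $\Psi=0$. Trivialize the line bundles at a point, so that both spinors lie in $\CC^2\otimes\CC^2$. In terms of the Pauli matrices $\sigma_i$, set
\[ T_{ij}(\psi)=\langle(\sigma_i\otimes\sigma_j)\psi,\psi\rangle,\qquad r_i(\psi)=\langle(\sigma_i\otimes 1)\psi,\psi\rangle. \]
The equation $\mu(\Psi)=0$ says that $T(\Psi_1)=-T(\Psi_2)$ and $r(\Psi_1)=0$.

Unitary changes of basis in the two factors act through $SO(3)\times SO(3)$, so they preserve $\det T$ and $|r|$. In suitable bases $\psi=\alpha\, e_1\otimes f_1+\beta\, e_2\otimes f_2$ with $\alpha,\beta\geq 0$, and then
\[ T={\rm diag}(2\alpha\beta,-2\alpha\beta,\alpha^2+\beta^2),\qquad r=(0,0,\alpha^2-\beta^2). \]
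Thus $\det T\leq 0$, with equality only if $\alpha\beta=0$. The determinants of $T(\Psi_1)$ and $T(\Psi_2)$ are opposite, so both vanish. For $\Psi_1$ we also have $\alpha=\beta$, hence $\Psi_1=0$. Then $T(\Psi_2)=0$, and so $\Psi_2=0$.
\QED

\begin{lem}
\label{estimate}
A bound on $\|\Phi(x)\|$ gives a bound on $\|\Psi\|_{L^{12}}$, and hence on the $L^6$ norms of $F_A^+$ and $F_B^+$, which is independent of $\ell$. On configurations with $\Psi_2\equiv 0$ it is also independent of $L$.
\end{lem}

\pf Write $F^+=(F_A^+,F_B^+)=\mu(\Psi)+\zeta$ and $D\Psi=\xi$. The Weitzenb\"ock formula is $D^*D=\nabla^*\nabla+{\cal R}+F^+\cdot$, where ${\cal R}$ comes from the scalar curvature and the fixed connections. Its action on $\Psi_1$ does not involve $L$. Pair the weak form of this formula with $\chi\Psi$, where $\chi=|\Psi|^8$. We have
\[ {\rm Re}\,\langle\nabla\Psi,\nabla(\chi\Psi)\rangle\geq\chi|\nabla\Psi|^2,\qquad |D(\chi\Psi)|\leq C\chi|\nabla\Psi|. \]
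After absorbing the gradient terms, lemma \ref{proper} and H\"older's inequality give
\begin{align*}
c\|\Psi\|_{L^{12}}^{12}&\leq C\int_X|\xi|^2|\Psi|^8+(1+|\zeta|)|\Psi|^{10}\\
&\leq C\|\xi\|^2_{L^6}\|\Psi\|^8_{L^{12}}+C(1+\|\zeta\|_{L^6})\|\Psi\|^{10}_{L^{12}}.
\end{align*}
\QED

Call a configuration {\em degenerate} if $\Psi_1\equiv 0$ or $\Psi_2\equiv 0$.

\begin{lem}
\label{nondeg}
If $L^2$ is large enough, $\Phi$ has no degenerate zero at any level.
\end{lem}

\pf If $\Psi_1\equiv 0$ then $F_B^+=0$, which forces $L^2\leq 0$. If $\Psi_2\equiv 0$ then $\|F_A^+\|_{L^2}$ is bounded independently of $L$ and $\ell$. For large $L^2$ this contradicts the Chern-Weil formula
\begin{equation}
\|F_A^+\|^2_{L^2}-\|F_A^-\|^2_{L^2}=4\pi^2(L^2+\ell).
\label{cw}
\end{equation}
\QED

From now on $L$ is fixed.

\subsection{Circle Action and Index}

Let $t\in S^1$ act by scalar multiplication on $\Psi_2$ and on the last two summands of ${\cal E}$. The map $\Phi$ is equivariant. The element $t=-1$ acts as the gauge transformation $(-1,-1)$. Hence $\TT=S^1/\pm1$ acts on the space $\hat{\cal B}_\ell$ of gauge classes of non-degenerate configurations. Weights will refer to $\TT$, so that $t^2$ has weight one.

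\begin{lem}
\label{fixed}
The gauge group acts freely on non-degenerate configurations. The action of $\TT$ on the Banach manifold $\hat{\cal B}_\ell$ is free away from its fixed set. The fixed set is the disjoint union of the pieces
\[ {\cal F}_e^+=\hat{\cal B}(s+e)\times\hat{\cal B}(s'-e),\qquad {\cal F}_e^-=\hat{\cal B}(s-2L-e)\times\hat{\cal B}(s'-e), \]
over the classes $e\in H^2(X,\ZZ)$ with $(L+e)^2=L^2+\ell$.
\end{lem}

\pf Suppose that $(g,u,t)$ fixes a non-degenerate $x$. Then $g$ is parallel, $u$ is constant, $g\Psi_2=t^{-1}\Psi_2$ and $g\Psi_1=u^{-1}\Psi_1$. If $t=\pm1$, it follows that $g=u=t$.

Otherwise $V=\lambda\oplus\lambda^{-1}$ is a parallel splitting, $g={\rm diag}(t,t^{-1})$, and $\Psi_2$ takes values in $\lambda^{-1}$. The spinor $\Psi_1$ takes values in $\lambda^{\pm1}$, and $u=t^{\mp1}$. Conversely, such a split configuration is fixed by $(g,u,t)$ for every $t$. The splitting is determined by $A$ and $\Psi_2$. Put $c_1(\lambda)=L+e$, and let $a$ be the connection on $\lambda$. The pair $(a,B)$ determines, and is determined by, the $Spin_c$ connections ${\bf B}_1$ on $S\otimes N\otimes\lambda^{\pm1}$ and ${\bf B}_2$ on $S'\otimes L\otimes\lambda^{-1}$. A split gauge transformation $({\rm diag}(z,z^{-1}),u)$ acts on these two bundles by $uz^{\pm1}$ and $z^{-1}$. This gives the stated products.
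\QED

We regard $\Phi$ as a $\TT$-equivariant Fredholm section of a Banach bundle ${\cal E}$ over $\hat{\cal B}_\ell$. Up to compact terms, its linearization is the sum of the operators $d_A^*+d_A^+$ and $d^*+d^+$, the two Dirac operators, and the zero map into $\CC^d$. The first two have indices $8c_2(V)-3(1+b^+)$ and $-(1+b^+)$. The Dirac operators have complex indices
\[ \frac{(c_1(s)\mp 2L)^2-\sigma}{4}-c_2(V). \]
The terms containing $L$ cancel in the sum, and we obtain
\begin{equation}
{\rm Ind}(\Phi)=c_1(s)^2-\sigma-4(1+b^+)-4\ell-2d=2d-4\ell.
\label{index}
\end{equation}

\subsection{Compactness}

\begin{defin}
A sequence $x_n\in{\cal A}_{\ell'}$ {\em converges weakly} to $x\in{\cal A}_\ell$ if there is a finite set $\Sigma\subset X$ with the following property. After applying gauge transformations of $N$ over $X$ and isomorphisms $V_{\ell'}\to V_\ell$ over $X\setminus\Sigma$, the fields converge uniformly and weakly in $L^6_1$: on $X$ in the case of $B_n$, and on compact subsets of $X\setminus\Sigma$ in the case of $A_n$ and the spinors.
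\end{defin}

The set $\Sigma$ is not recorded in the limit.

\begin{thm}
\label{compact}
Let $x_n$ be configurations with $\Phi(x_n)$ bounded. Then their levels are bounded, and a subsequence of constant level $\ell'$ converges weakly to a configuration of level $\ell\geq\ell'$. If $\ell=\ell'$, one can take $\Sigma=\emptyset$.

If the $x_n$ are fixed points, they lie in finitely many pieces ${\cal F}_e^\pm$. A sequence in one piece has a subsequence converging with $\Sigma=\emptyset$, and the limit is degenerate or lies in the same piece.
\end{thm}

\pf By lemma \ref{estimate}, the $B_n$ are bounded in $L^6_1$ in Coulomb gauge. By the same lemma and (\ref{cw}), the levels and the norms $\|F_{A_n}\|_{L^2}$ are bounded.

We use two theorems of Uhlenbeck. First, an $L^2_1$ connection on a ball with $\|F\|^2_{L^2}<\epsilon$ can be written as $d+a$, with $d^*a=0$ and $\|a\|_{L^2_1}\leq C\|F\|_{L^2}$ \cite{U1}. Second, a locally $L^2_1$ connection on a punctured ball with $F\in L^2$ extends, in a suitable gauge, to an $L^2_1$ connection across the puncture \cite{U2}.

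For small $\epsilon$, an $L^6$ bound on $F^+$ gives an interior $L^6_1$ bound on such a form $a$. Indeed, if $\chi$ is a cut-off function, then
\[ (d^*+d^+)(\chi a)+(a\wedge\chi a)^+=\chi F^++O(|d\chi|\,|a|) \]
is bounded in $L^4$. Multiplication by $a$ has small norm from $L^r_1$ to $L^r$ for $r=2,3$, since $\|a\|_{L^4}$ is small. Hence $\chi a$ is bounded in $L^3_1\subset L^{12}$. Then $a\wedge a$ is bounded in $L^6$, and the linear elliptic estimate applies.

Pass to a subsequence for which the measures $|F_{A_n}|^2$ converge, and let $\Sigma$ be the set of atoms of mass at least $\epsilon$. Away from $\Sigma$ the connections are locally bounded in $L^6_1$. So are the spinors, by the Dirac equations and the $L^{12}$ bound. Patching the local gauges \cite[\S 4.4.2]{DK} gives a limit on $X\setminus\Sigma$, with $F_A\in L^2$ and $F_A^+\in L^6$.

By the preceding two paragraphs $A$ extends to an $L^6_1$ connection on a bundle over $X$. The spinors are in $L^{12}$, and $D\Psi\in L^6$ away from $\Sigma$. A cut-off argument shows that this holds distributionally on $X$, so $\Psi\in L^6_1$.

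The Chern-Weil forms converge as distributions on $X\setminus\Sigma$, since locally they are differentials of Chern-Simons forms which converge weakly. The densities $|F^+_{A_n}|^2$ are bounded in $L^3$ and do not concentrate. By (\ref{cw}), $4\pi^2(\ell-\ell')$ is therefore the total mass of $\Sigma$. This proves the first part.

For fixed points, the $L^2$ bound on the curvature leaves finitely many possibilities for $c_1(\lambda)$. In each piece the abelian connections are bounded in $L^6_1$ in Coulomb gauge, which proves the second part.
\QED

\subsection{Perturbation}

\begin{defin}
A gauge equivariant map $P$ from $\bigsqcup_\ell{\cal A}_\ell$ to $\CC$ or to ${\cal E}$ is {\em tame} if it satisfies the following conditions.

\noindent (1) It is smooth with respect to the $C^0$ norm on ${\cal A}_\ell$. The map and each of its derivatives are bounded, uniformly in $x$ and $\ell$.

\noindent (2) If $x_n$ converges weakly to $x$, then $P(x_n)$ converges to $P(x)$ in norm, under the identifications that define the convergence.
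\end{defin}

Products of tame maps with tame functions are tame. The derivative of a tame section is compact on $L^6_1$, so that adding it to $\Phi$ preserves the Fredholm property, the index and the orientation.

We now construct enough tame maps. Fix $r_0$ smaller than the injectivity radius, and a continuous function $\kappa\geq0$ on $X\times X$ which is positive exactly when the distance is less than $r_0$. Let $\Pi_A(y,z)$ be parallel transport along the short geodesic from $z$ to $y$, and put
\[ (K_Av)(y)=\int_X\kappa(y,z)\,\Pi_A(y,z)\,v(z)\,dz. \]
Define $K_B$ on sections of $N$ in the same way. Fix countable $C^0$-dense sets of functions $f$, including $f=1$, of sections $\phi$ of $S^+$, and of sections $\phi'$ of $S'^+\otimes L$. Write $\tilde\Psi_i=(1+|\Psi_i|^2)^{-1/2}\Psi_i$, and let $J$ be the quaternionic structure of $V$.

We define two countable families of rules that assign continuous sections to a configuration. The family ${\cal V}$, of sections of $V$, is generated by the contractions $\langle\tilde\Psi_2,\phi'\rangle$ under the operations $v\mapsto Jv$ and $v\mapsto K_A(fv)$. The family ${\cal N}$, of sections of $N$, is generated by the contractions $\langle\tilde\Psi_1,\phi\otimes v\rangle$, with $v\in{\cal V}$, under the operations $\nu\mapsto K_B(f\nu)$. The {\em coordinate functions} are
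\[ \int_Xf\langle v,v'\rangle,\qquad\int_Xf\langle\nu,\nu'\rangle\qquad(v,v'\in{\cal V},\ \nu,\nu'\in{\cal N}). \]
The action of $t$ multiplies each $v$ and each $\nu$ by $t$ or $t^{-1}$. Hence the coordinate functions have weights $0$ or $\pm1$. Notice that every $\nu$ vanishes at degenerate configurations.

\begin{lem}
\label{separate}
The coordinate functions are tame, and they separate the points of $\bigsqcup_\ell\hat{\cal B}_\ell$. At a non-degenerate configuration, the sections in ${\cal V}$ span every fibre of $V$, and the sections $K_B(f\nu)$ span every fibre of $N$.
\end{lem}

\pf Unitary parallel transport depends smoothly on a $C^0$ connection, with bounded derivatives. Thus $v$ and $\nu$ satisfy (1) as maps into $C^0$. Under weak convergence they converge boundedly and pointwise on $X\setminus\Sigma$. This follows by induction and dominated convergence: for $y\notin\Sigma$, the geodesic from $z$ to $y$ misses $\Sigma$ for almost every $z$. The sections $K_B(f\nu)$ converge at every point of $X$, since $B_n$ converges uniformly. In particular the coordinate functions are tame.

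If $\Psi_2\not\equiv0$, some $v$ is non-zero somewhere. If $v(z)\neq0$ and $y$ is within distance $r_0$ of $z$, then $K_A(fv)(y)\neq0$ for some $f$. Since $X$ is connected, the sections in ${\cal V}$ have no common zero. The pair $v,Jv$ spans $V$ wherever $v\neq0$. If also $\Psi_1\not\equiv0$, then some $\nu$ is non-zero somewhere, and the same argument applies to $N$.

Suppose that two non-degenerate configurations $x,x'$ have the same coordinates. Then all the pointwise inner products $\langle v,v'\rangle$ agree. Hence there is a continuous bundle isometry $g$ with $gv(x)=v(x')$ for all $v\in{\cal V}$. It commutes with $J$, so it is an isomorphism of $SU(2)$-bundles, and the levels agree. Applying this identity to $K_A(fv)$ for all $f$ and $v$ gives
\[ g(y)\,\Pi_A(y,z)=\Pi_{A'}(y,z)\,g(z) \]
for nearby $y$ and $z$. Thus $g$ is $C^1$ and carries $A$ to $A'$, and it follows that $g\in L^6_2$. In the same way we find $u$ carrying $B$ to $B'$ and each $\nu(x)$ to $\nu(x')$. The generators of the two families show that $(g,u)$ also matches the spinors.
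\QED

Consider the following sections, with values in the various summands of ${\cal E}$. Each depends linearly on a coefficient $c$, and ${\rm pr}$ denotes the real orthogonal projection of ${\rm End}(V)$ onto ${\mathfrak{su}}(V)$:
\[ \begin{array}{ll}
{\rm pr}(c\otimes v\otimes v'^*), & c\in L^6(\Lambda^+\otimes\CC);\\
c, & c\in L^6(i\Lambda^+);\\
c\otimes\nu\otimes v, & c\in L^6(S^-);\\
c\otimes v, & c\in L^6(S'^-\otimes L);\\
c\otimes K_B(f\nu)(y_0),\quad & c\in\CC^d.
\end{array} \]
They are tame, by the first paragraph of the last proof and dominated convergence. A {\em frame} is a finite sum $P_c$ of such sections, with the coefficients collected in a separable Banach space ${\cal W}$.

Give each coefficient the weight, $0$ or $\pm1$, that makes $(x,c)\mapsto P_c(x)$ equivariant. After conjugating some complex structures we have ${\cal W}={\cal W}^0\oplus{\cal W}^1$, with weights zero and one. By lemma \ref{separate}, every compact subset of $\hat{\cal B}_\ell$ has a neighbourhood on which, for a suitable frame, $c\mapsto P_c(x)$ is a split surjection ${\cal W}\to{\cal E}_x$. At a fixed point it then maps ${\cal W}^0$ onto the fixed part ${\cal E}_x^0$.

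\section{Localization}
\label{loc}

\subsection{The Fixed Loci}

On each piece ${\cal F}_e^\pm$, the section $\Phi$ restricts to a Fredholm section of ${\cal E}^0$. We orient it by the orientation of $H^+$ and the complex structures, as in the abelian theory. The pieces ${\cal F}_e^+$ with $e\in\Tors$ will be called {\em principal}. They lie at level zero.

\begin{prop}
\label{euler}
The restriction of $\Phi$ to each piece has compact zero set. On a principal piece it has index zero, and its Euler class is
\[ \binom{d}{d/2}\,SW(s+e)\,SW(s'-e) \]
times the class of a point. On every other piece its Euler class vanishes.
\end{prop}

\pf The stabilizer found in lemma \ref{fixed} acts on $N_{y_0}$ by $ut=t^{1\mp1}$. Thus ${\cal E}^0$ consists of the targets of the two abelian equations, together with $N_{y_0}^{\oplus d}$ in the case of ${\cal F}_e^+$. On ${\cal F}_e^+$ the line bundle $N_{y_0}$ has Chern class $U_1+U_2$, because $u=(uz)z^{-1}$.

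Write $\psi_1,\psi_2$ for the two abelian spinors and $q_i=q(\psi_i)$. The curvature equations are $F_B^+=q_1$ and $F_a^+=\pm q_1-q_2$. Equivalently,
\[ F^+_{{\bf B}_i}=\sum_jG_{ij}\,q_j+\eta_i,\qquad G=\begin{pmatrix}2&\mp1\\ \mp1&1\end{pmatrix}, \]
where the $\eta_i$ come from the fixed connections. Deform $G$ linearly to the identity, and deform the $\eta_i$ to generic perturbations. The matrix stays positive definite, so the proof of lemma \ref{estimate} applies. By abelian gauge fixing and the elliptic estimates, the parametrized moduli space is compact, if solutions with a vanishing spinor are included.

A solution with $\psi_i\equiv0$ requires the vanishing of the harmonic part of $\sum_j(G^{-1})_{ij}(F^+_{{\bf B}_j}-\eta_j)$. This is a condition of codimension $b^+\geq2$ on the parameters, and a generic path avoids it after the initial time. At the initial time there is no such solution, by lemma \ref{nondeg}. Therefore the Euler classes on ${\cal F}^-_e$ and ${\cal F}^+_e$ are
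\[ [M(s-2L-e)]\times[M(s'-e)] \]
and
\[ (U_1+U_2)^d\cap\big([M(s+e)]\times[M(s'-e)]\big). \]

The first is zero by the choice of $L$. If the second is non-zero, then $s+e$ and $s'-e$ are basic and their dimensions add up to at least $2d$. By maximality both dimensions equal $d$. The midpoint of their real Chern classes is the vertex $c_1(s)$, so $e$ is torsion. The binomial theorem gives the value in that case.
\QED

\subsection{Thickening}

The non-principal pieces may contain solutions, at any level, even though their Euler classes vanish. We deal with them by a finite dimensional thickening large enough to contain the null-homologies. The approximation argument is familiar from the theory of Fredholm manifolds \cite{Muk}.

Given a frame, a finite dimensional invariant subspace $W=W^0\oplus W^1\subset{\cal W}$ and a number $R>0$, consider the equation
\begin{equation}
\Phi(x)+P_w(x)=0,\qquad w\in W,\quad|w|<R.
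\label{thick}
\end{equation}
For a non-principal piece ${\cal F}$, let $F$ be the manifold of solutions in ${\cal F}\times W^0$ at which (\ref{thick}) is transverse as a section of ${\cal E}^0$.

\begin{prop}
\label{kill}
The frame, $W$ and $R$ can be chosen so that the following hold.

\noindent (a) The equation (\ref{thick}) on $\hat{\cal B}_\ell\times W$ is transverse at $(x,0)$, for every fixed zero $x$ of $\Phi$.

\noindent (b) For every non-principal piece, the class $\tau^0\in H^*_c(F)$ of (\ref{tau}) is zero.
\end{prop}

\pf The fixed zeros of $\Phi$ form compact subsets of finitely many pieces. Hence (a) holds for some frame and some subspace $W_1$. Condition (b) is automatic for a piece without zeros. We ignore $R$ until the end of the proof.

Let ${\cal F}$ be one of the remaining non-principal pieces. Let $F_1$ be its manifold for $W_1$, and let $\gamma$ be a cycle in $F_1$ dual to $\tau^0$. If $W\supset W_1$, then $F_1$ is a submanifold of $F$, cut out transversely by the projection to $W^0/W_1^0$. Thus $\gamma$ is also dual to $\tau^0$ in $F$. It suffices to make $\gamma$ bound in $F$. This property survives further enlargements, so we can treat the pieces one at a time.

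By proposition \ref{euler}, the image of $\gamma$ bounds a singular chain in ${\cal F}$. Enlarge the frame so that ${\cal W}^0\to{\cal E}^0_x$ is split surjective on a neighbourhood ${\cal O}\subset{\cal F}$ of the supports of the cycle and the chain. Then
\[ {\cal Y}=\{(x,c)\in{\cal O}\times{\cal W}^0\mid\Phi(x)+P_c(x)=0\} \]
is a Banach manifold, and an affine bundle over ${\cal O}$. Hence $\gamma$ bounds a chain in ${\cal Y}$. Let $\Gamma\subset{\cal Y}$ be a compact set supporting $\gamma$ and this chain.

The projection ${\cal Y}\to{\cal W}^0$ is Fredholm. We can therefore choose a finite dimensional space $W_2^0\supset W_1^0$ such that $\pi:{\cal Y}\to{\cal W}^0/W_2^0$ is a submersion near $\Gamma$. Notice that $\pi$ vanishes on $\gamma$. Using a partition of unity, approximate $\pi|_\Gamma$ uniformly by a map $\pi'$ which vanishes on $\gamma$ and takes values in a finite dimensional subspace $W^0/W_2^0$.

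Cover $\Gamma$ by finitely many charts in which $\pi$ is a linear projection, and take a subordinate partition of unity $\rho_i$ on $\Gamma$. These are chosen before $\pi'$. Move each point $p\in\Gamma$ successively in the charts, translating its $\pi$-coordinate by $\rho_i(p)(\pi'(p)-\pi(p))$. If $\pi'$ is close enough to $\pi$, all these moves are defined and stay in the region where $\pi$ is a submersion. They fix $\gamma$, and they produce a map $\iota:\Gamma\to{\cal Y}$ with $\pi\circ\iota=\pi'$.

At the points of $\iota(\Gamma)$ we have $c\in W^0$, and the projection to ${\cal W}^0$ is transverse to $W^0$. This says that $\iota(\Gamma)\subset F$, so $\gamma$ bounds in $F$. Finally take $R$ so large that the finitely many cycles and chains constructed lie in $\{|w|<R\}$.
\QED

For $e\in\Tors$, let $F_e$ be the set of solutions of (\ref{thick}) in ${\cal F}_e^+\times W^0$ at which the full equation on $\hat{\cal B}_0\times W$ is transverse. It contains the solutions in this piece with $w=0$.

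It remains to obtain transversality away from the fixed points. We extend the notion of tameness to maps that also depend on $w\in W$, requiring (1) and (2) jointly in $(x,w)$.

\begin{lem}
\label{generic}
There is a $\TT$-equivariant tame section $Q(x,w)$ such that the equation
\begin{equation}
\Phi(x)+P_w(x)+Q(x,w)=0
\label{final}
\end{equation}
is transverse at all non-fixed points of $\bigsqcup_\ell\hat{\cal B}_\ell\times W$. It vanishes when $x$ is degenerate, and it vanishes with its first derivative at the fixed points.
\end{lem}

\pf Let $(x,w)$ be a non-fixed point. There is a tame function $\varphi$ of weight one that is non-zero at $(x,w)$. If $x$ is not fixed, lemma \ref{separate} provides a coordinate function or its conjugate. Otherwise take a $W^1$-coordinate of $(1+|w|^2)^{-1/2}w$. After multiplying by a suitable $\int_X|\nu|^2$, we may assume that $\varphi$ vanishes at degenerate configurations.

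Choose a frame $P'$ that is surjective near $x$. The sections
\[ |\varphi|^2P'_{c^0+\varphi c^1},\qquad c^0\in{\cal W}'^0,\quad c^1\in{\cal W}'^1, \]
are tame and equivariant, and have the required vanishing properties. Their values fill the fibre of ${\cal E}$ at all points near $(x,w)$.

By separability we obtain a sequence $Q_i$ of such sections whose values span a dense subspace at every non-fixed point. Choose $\epsilon_i>0$ so that $\sum\epsilon_i\|Q_i\|_{C^r}<\infty$ for every $r$. Then $\sum a_i\epsilon_iQ_i$ is tame for each summable real sequence $(a_i)$. With $(a_i)$ as a parameter the equation is transverse, since the linearization in $x$ has closed range of finite codimension. The Sard-Smale theorem completes the proof.
\QED

Let $F'$ be the union of the manifolds $F$ of the non-principal pieces. Define $Z$ to be the set of non-fixed solutions of (\ref{final}) with $|w|<R$, at all levels, together with $F'$ and the $F_e$. Give $Z$ the metrizable topology defined by $w$ and the coordinate functions. The action of $\TT$ is continuous. By theorem \ref{compact}, only finitely many levels and pieces occur.

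\begin{lem}
\label{space}
The space $Z$ is locally compact, and its subset $\{w=0\}$ is compact. The part $Z_{\geq\ell}$ of level at least $\ell$ is closed, and so is the part lying in each fixed piece. On each level the topology is the one induced by $\hat{\cal B}_\ell\times W$.
\end{lem}

\pf Consider first all non-degenerate solutions of (\ref{final}). Along a sequence of them with $w$ bounded, $\Phi$ is bounded, so a subsequence converges weakly. By tameness the limit solves (\ref{final}) and the coordinate functions converge. The limit is non-degenerate if some $\int_X|\nu|^2$ is bounded away from zero. Thus the sets $\{|w|\leq R',\ \int_X|\nu|^2\geq\delta\}$ are compact, and every point has a neighbourhood of this form. The limit is also non-degenerate when $w=0$, by lemma \ref{nondeg} and the vanishing of $Q$ at degenerate configurations. Hence $\{w=0\}$ is compact.

If a sequence converges in the topology just defined, lemma \ref{separate} identifies its limit with the weak limit of a subsequence. The assertions about closed sets now follow from theorem \ref{compact}. Each $F$ or $F_e$ is open among the fixed solutions of its piece. So $Z$ is open in the space of all non-degenerate solutions, provided that the last assertion of the lemma holds for this larger space.

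To prove that assertion, suppose that a sequence and its limit have the same level, so that $\Sigma=\emptyset$. In local Coulomb gauges, along a subsequence, the fields converge uniformly and the tame terms converge in $L^6$. The elliptic estimates for $d^*+d^+$ and $D$ then give strong convergence in $L^6_1$. The transition functions converge in $L^6_2$, and patching gives convergence in $\hat{\cal B}_\ell\times W$. The converse follows from the continuity of the coordinate functions.
\QED

Put $n=2d+\dim W$. By (\ref{index}), the non-fixed part of $Z$ at level $\ell$ is a manifold of dimension $n-4\ell$, with a free action of $\TT$. The open set
\[ Z^\circ=Z\setminus(F'\cup Z_{\geq1}) \]
is a smooth $n$-manifold whose fixed set is the union of the $F_e$. Each $F_e$ has dimension $\dim W^0$. Its normal bundle is a complex bundle of weight one and of rank $d+r$, where $r=\dim_\CC W^1$.

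\subsection{Orientation}

We use two results of Donaldson \cite[\S 3]{D}. The determinant line of $d_A^*+d_A^+$ has a gauge invariant orientation over the space of $SU(2)$-connections. At a connection that preserves a splitting $\lambda\oplus\lambda^{-1}$, this line is also oriented by $H^+$ and the complex structure on the summand $\lambda^2$ of ${\mathfrak{su}}(V)$. The orientations defined by two splittings $\lambda,\lambda'$ differ by $(-1)^{(c_1(\lambda)-c_1(\lambda'))^2}$ \cite[Proposition 3.25]{D}.

Choose such an orientation. Together with the orientations of $H^+$ and $W$, and the complex structures on the remaining terms of the linearization, it orients $Z^\circ$. Orient $F_e$ by the orientation of $Z^\circ$ and the complex structure of its normal bundle.

\begin{lem}
\label{sign}
There is a sign $\varepsilon$, independent of $e\in\Tors$, such that
\[ \int_{F_e}\tau^0=\varepsilon\binom{d}{d/2}\,SW(s+e)\,SW(s'-e). \]
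\end{lem}

\pf By proposition \ref{euler}, we only have to compare orientations. The bundles $\lambda$ of the principal pieces differ by torsion, so by Donaldson's formula they define the same orientation.

At a fixed point, the linearization splits into a fixed and a moving part. Up to compact terms, the fixed part becomes the sum of the two abelian operators and the zero map to $\CC^d$, after a linear change of variables which does not depend on $e$. The moving part consists of $d^*+d^+$ coupled to $\lambda^2$, and the Dirac operators on $S\otimes N\otimes\lambda^{-1}$ and $S'\otimes L\otimes\lambda$. Their weights are $1$, $-1$ and $1$. Conjugating the second of these changes the orientation by the parity of its complex index. That index depends only on real Chern classes.
\QED

\subsection{The Quadratic Relation}

\pfof{theorem \ref{vanish}} We use equivariant Alexander-Spanier cohomology with compact supports, $H^*_{\TT,c}$. It is a module over $H^*(B\TT)=\QQ[m]$, and it has a long exact sequence for every closed invariant subset. For a free action it is the compactly supported cohomology of the quotient.

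Since $\{w=0\}$ is compact, the equivariant Thom class of $W$ pulls back to a class
\[ \tau\in H^{n-2d}_{\TT,c}(Z). \]
Its restriction to the fixed set is $m^r\tau^0$. By proposition \ref{kill} it restricts to zero on the closed set $F'$. Hence it lifts to a class $\tau'$ with compact support in $Z\setminus F'$.

The class $m^{d-1}\tau'$ has degree $n-2$; here we use that $d>0$. The action on $Z_{\geq1}\setminus F'$ is free, and the quotient has a finite filtration by closed sets whose strata are manifolds of dimension at most $n-5$. Its cohomology therefore vanishes in degree $n-2$. So $m^{d-1}\tau'$ lifts to a class $\theta\in H^{n-2}_{\TT,c}(Z^\circ)$. The restriction of $\theta$ to $F_e$ is $m^{d-1+r}\tau^0$.

The integral of $\theta$ over the oriented $n$-manifold $Z^\circ$ vanishes by degree. Apply the localization formula \cite{AB}, which holds for compactly supported classes. Since $\tau^0$ has top degree on $F_e$, only the leading term $m^{d+r}$ of the normal Euler class contributes. We get
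\[ 0=\int_{Z^\circ}\theta=\frac1m\sum_{e\in\Tors}\int_{F_e}\tau^0. \]
By lemma \ref{sign}, this is the relation (\ref{relation}).

The relation holds for every $s'\in s+\Tors$. It says that $\sum_eSW(s+e)[e]$ has square zero in the group algebra $\QQ[\Tors]$. This algebra is a product of fields, so $SW(s)=0$, contrary to the choice of $s$.
\QED

\section{Spin Manifolds}
\label{spin}

We turn to the second part of the argument.

\begin{prop}
\label{nonzero}
Let $X$ be a closed spin four-manifold with $b_1=0$, $\sigma=-16k$ and $b^+=b=2k+3$, where $k$ is a positive multiple of four. Let $s_0$ be the $Spin_c$ structure defined by the spin structure. Then $SW(s_0)\neq0$.
\end{prop}

The proof requires the monopole map and two facts from $KO$-theory.

\subsection{The Monopole Map}

Let $G=Pin(2)=S^1\cup jS^1$, acting on the quaternions $\HH$ by multiplication. Let $\tilde\RR$ be the sign representation of $G/S^1=\ZZ_2$. We write $S^E$ for the one-point compactification of a representation $E$.

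Furuta's finite dimensional approximation \cite{Fu}, \cite{BF} is a based $G$-map
\[ f:S^{E}\wedge S^{q\tilde\RR}\longrightarrow S^{E'}\wedge S^{q\tilde\RR}\wedge S^{b\tilde\RR},\qquad E=\HH^{k+p},\quad E'=\HH^p, \]
which is the standard inclusion on the $S^1$-fixed sphere $S^{q\tilde\RR}$. After suspension we may assume that $p$ is even and that $8\mid q$. It induces a map
\[ \bar f:Y=(S^E/S^0)\wedge S^{q\tilde\RR}\longrightarrow S^{E'}\wedge S^{q\tilde\RR}\wedge(S^{b\tilde\RR}/S^0). \]

The circle acts freely on $Y$ away from the base point, with quotient the $(q+1)$-fold suspension of $\CC P^{2(k+p)-1}_+$. Let $\Omega$ be the product of the $S^1$-equivariant Thom class of $E'\oplus q\tilde\RR$ with the generator of $H^b(S^b/S^0,\ZZ)$. The comparison theorem of Bauer and Furuta \cite[\S 3]{BF} says that, under the suspension isomorphism,
\begin{equation}
\bar f^*\Omega=\pm SW(s_0)\,U^{2p+(b-1)/2}\in H^*(\CC P^{2(k+p)-1}).
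\label{hurewicz}
\end{equation}

\subsection{Equivariant $KO$-theory}

A spin representation of dimension divisible by eight has a Bott class, and multiplication by this class is an isomorphism in $KO_G$ \cite{A2}. We identify $RO(G)$ with its image in the ring of complex characters. Let $\iota$ be the character of $\tilde\RR$, and $h$ that of $\HH=\CC^2$. On $z\in S^1$ they take the values $1$ and $z+z^{-1}$, and at $j$ they take the values $-1$ and $0$.

The Bott class $\beta$ of $8\tilde\RR$ comes from $KO_{\ZZ_2}$, and restricts to $8(1-\iota)$ at the origin. For even $p$, the Bott class of $\HH^p$ restricts to $(2-h)^p$. Let $\xi\in\KO_G(S^{6\tilde\RR})$ be the restriction of $\beta$, and set
\[ \xi_k=(8(1-\iota))^{k/4}\,\xi. \]

The next lemma is a form of the computation behind the inequality $b\geq2k+3$ of Furuta and Kametani \cite{FK}; see also \cite{Sch}, \cite{Lin}.

\begin{lem}
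\label{algebra}
There is no $\alpha\in\KO_G(S^{6\tilde\RR})$ with $(2-h)^{k+p}\alpha=(2-h)^p\xi_k$.
\end{lem}

\pf A real $G$-bundle over a space with trivial $S^1$-action splits according to the characters $z^{\pm i}$ of the circle, $i\geq0$. The summand with $i=0$ is a real $\ZZ_2$-bundle. For $i>0$ it is a complex bundle on which $j$ acts antilinearly, with $j^2=(-1)^i$. Accordingly $KO_G$ splits as the sum of $KO_{\ZZ_2}$, a copy of $KR$ for each even $i>0$, and a copy of its quaternionic version for each odd $i$. By $(1,1)$-periodicity \cite{A1}, \cite{Du}, the summand of $\KO_G(S^{6\tilde\RR})$ with $i>0$ is $KO^6(pt)=\ZZ_2$ if $i$ is even, and $KSp^6(pt)=0$ if $i$ is odd.

Use the cofibrations
\begin{equation}
S^{(l-1)\tilde\RR}\to S^{l\tilde\RR}\to(G/S^1)_+\wedge S^l.
\label{cofibre}
\end{equation}
The cokernel of the restriction from $S^{8\tilde\RR}$ to $S^{7\tilde\RR}$ embeds in $KO^{-7}_{S^1}(pt)=0$. The cokernel of the restriction from $S^{7\tilde\RR}$ to $S^{6\tilde\RR}$ embeds in $KO^{-6}_{S^1}(pt)$, compatibly with the splitting. That group is zero for $i=0$ and torsion free for $i>0$. Hence both restrictions are onto, and $\xi$ generates $\KO_G(S^{6\tilde\RR})$ over $RO(G)$.

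Suppose that $\chi\in RO(G)$ annihilates $\xi$, and let $a_0+a_1\iota$ be its component with $i=0$. Restriction to the origin gives $a_0=a_1$. Since the other irreducible characters vanish at $j$, we have $\chi(j)=0$. For even $i>0$, the two dimensional real representation of weight $i$ multiplies $\xi$ to the generator of $\ZZ_2$, so it has even multiplicity in $\chi$. Thus all even powers of $z$, including $z^0$, have even coefficients in $\chi(z)$.

If $\alpha=\rho\,\xi$ were a solution, these conclusions would apply to
\[ \chi=(2-h)^{k+p}\rho-(2-h)^p(8(1-\iota))^{k/4}. \]
Evaluation at $j$ gives $\rho(j)=1$, so the constant term of $\rho(z)$ is odd. On the circle, since $k>0$,
\[ \chi(z)\equiv(z+z^{-1})^{k+p}\rho(z)\pmod 2. \]
The exponent $k+p$ is even, and $\ZZ_2[z,z^{-1}]$ is an integral domain. Therefore the even part of $\rho(z)$ vanishes modulo two, which is a contradiction.
\QED

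\begin{lem}
\label{free}
If $l$ is odd, $KO^{-6}(\CC P^l)$ is torsion free.
\end{lem}

\pf This is part of Fujii's computation \cite{Fuj}. The cells of positive dimension of $\CC P^{l-1}$ are attached in pairs by the Hopf map, and the $KO$-theory of each pair is the complex $K$-theory of an even sphere. Thus $\KO^*(\CC P^{l-1})$ is free and concentrated in even degrees. The top cell adds $KO^{-6-2l}(pt)=\ZZ$, and the base point adds $KO^{-6}(pt)=0$.
\QED

\pfof{proposition \ref{nonzero}} Suppose that $SW(s_0)=0$. We shall construct the class forbidden by lemma \ref{algebra}.

Work first in $KO_{\ZZ_2}$. Consider the coboundary
\[ \delta\xi_k\in\KO^1_{\ZZ_2}\big((S^{b\tilde\RR}/S^0)\wedge S^{6\tilde\RR}\big) \]
for the pair $(S^{b\tilde\RR},S^0)$. Since $b+5=8(k/4+1)$, the restriction of $\xi_k$ to $S^{5\tilde\RR}$ extends over $S^{b\tilde\RR}\wedge S^{5\tilde\RR}$, as the Bott class $\beta^{k/4+1}$. Hence $\delta\xi_k$ restricts to zero on $(S^{b\tilde\RR}/S^0)\wedge S^{5\tilde\RR}$.

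Let $I$ denote the homomorphism induced by the second map of (\ref{cofibre}), for $l=6$. By exactness, $\delta\xi_k=I(y)$ for some
\[ y\in\KO^1\big((S^b/S^0)\wedge S^6\big)=\KO^1(S^{b+6})\oplus\KO^1(S^7)=\ZZ\oplus0. \]
In particular the Chern character of $y$ is a multiple of the top class.

Now regard these classes as equivariant for $G$ and $S^1$ respectively. Let $\Theta$ be the Bott class of $E'\oplus q\tilde\RR$, and consider
\[ \bar f^*(\Theta y)\in\KO^1_{S^1}(Y\wedge S^6)\cong KO^{-6}(\CC P^{2(k+p)-1}). \]
The equivariant Chern character of $\Theta y$ is the suspension of $\Omega$ times a power series in $U$. By (\ref{hurewicz}), the class $\bar f^*(\Theta y)$ has zero Chern character. It is therefore torsion, and it vanishes by lemma \ref{free}.

On the other hand, $f$ restricts to the inclusion $S^{q\tilde\RR}\to S^{E'}\wedge S^{q\tilde\RR}$. Under this inclusion $\Theta\xi_k$ pulls back to $(2-h)^p\beta^{q/8}\xi_k$. The naturality of $\delta$ and $I$ gives
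\[ \delta\big((2-h)^p\beta^{q/8}\xi_k\big)=\bar f^*(\Theta\,\delta\xi_k)=I\big(\bar f^*(\Theta y)\big)=0 \]
in $\KO^1_G(Y\wedge S^{6\tilde\RR})$. Thus $(2-h)^p\beta^{q/8}\xi_k$ extends over $S^E\wedge S^{q\tilde\RR}\wedge S^{6\tilde\RR}$. The extension is the Bott class of $E\oplus q\tilde\RR$ times some $\alpha\in\KO_G(S^{6\tilde\RR})$. Restricting again and cancelling $\beta^{q/8}$, we find $(2-h)^{k+p}\alpha=(2-h)^p\xi_k$. This contradicts lemma \ref{algebra}.
\QED

\subsection{Intersection Forms}

\pfof{theorem \ref{main}} Suppose that $b\leq2k+3$. After connected sums with $S^2\times S^2$, we may assume that $b=2k+3$. Spin surgery on loops that represent a basis of $H_1(X,\ZZ)$ modulo torsion makes $b_1=0$, without changing the intersection form. Then
\[ d(s_0)=4k-(1+b)=2k-4>0. \]
Theorem \ref{vanish} gives $SW(s_0)=0$, which contradicts proposition \ref{nonzero}.
\QED

\pfof{corollary \ref{cor}} The inequality $b\geq3k$ follows from \cite{Fu} for $k=1$, from (\ref{hlsx}) for $k=2,3$, and from theorem \ref{main} for $k=4$. If $k\geq5$, then (\ref{hlsx}) gives $b_2=16k+2b\geq104$. This proves the first assertion.

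Let $X$ be simply connected with $b_2<104$. If its form is even, it is that of a connected sum of copies of $\pm K3$ and $S^2\times S^2$, by what we have just shown. If its form is odd, it is diagonalizable, by the classification of indefinite forms and Donaldson's theorem \cite{D} in the definite case. By Freedman's theorem \cite{Fr}, closed simply connected smooth four-manifolds with the same form are homeomorphic.
\QED

\end{document}
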